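\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Qa}{\mathbb{Q}^{\mathrm{alg}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\form}[1]{\langle #1\rangle}

\begin{document}

\title[Rational curves on Kummer varieties]{Rational curves on Kummer varieties\\ and ranks of twists over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rational curves on the Kummer variety of a generic hyperelliptic Jacobian of genus at least three: they are the images of the multiples of the curve and of their translates by points of order two.
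More generally, we give an explicit basis, modulo constants and over $\mathbb{Q}$, of the points of this Jacobian over the maximal abelian extension of $\mathbb{C}(t)$.
In particular, all its quadratic twists over $\mathbb{C}(t)$ have rank at most one.
We also show that no hyperelliptic curve dominates four generic elliptic curves.
The bounds three and four are optimal.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $A$ be an abelian variety over an algebraically closed field $k$ of characteristic zero.
We are interested in the rational curves on the Kummer variety $A/\{\pm1\}$.
Finding them amounts to finding the nonconstant maps from hyperelliptic curves to $A$, or again the nontorsion points on the quadratic twists of $A$ over $k(t)$.
In the last form the problem is related to Honda's conjecture \cite{Honda}, which predicts that the ranks in a family of quadratic twists over a number field are bounded.
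Replacing quadratic by abelian extensions, one arrives at the groups $A(K^{\mathrm{ab}})$, whose study goes back to Frey and Jarden \cite{FJ}.

Pirola \cite{Pirola} proved that the Kummer variety of a generic abelian variety of dimension $g\geq3$ contains no rational curve.
Naranjo and Pirola \cite{NP} extended this to the very general member of any family of simple principally polarized abelian varieties with at least $2g$ moduli.
Their bound cannot be lowered, since the Jacobian $J$ of a hyperelliptic curve
$$
 X:\quad y^2=f(x)=\prod_{j=1}^{2g+2}(x-c_j)
$$
has $2g-1$ moduli and contains $X$.
Indeed, every nonconstant $h\in k(t)$ gives a point
$$
 P_h=\left[\left(h,\sqrt{f(h)}\right)-(c_1,0)\right]\in J\left(k(t)\left(\sqrt{f(h)}\right)\right).
$$
To our knowledge it was open whether a generic $J$ contains hyperelliptic curves other than those obtained from $X$, and whether the ranks of its twists are bounded.
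The closest results we know concern curves whose entire Jacobian is isogenous to $J$ or to a power of $J$, see \cite{NP,GFS}.

Our first theorem answers both questions, and does so for all abelian covers of the line at once:

\begin{Theorem}\label{thm:intro1}
Let $g\geq3$, let $c_1,\dots,c_{2g+2}\in k$ be algebraically independent over $\mathbb{Q}$, and let $Y\rightarrow\PP^1$ be a connected Galois cover with abelian group.
The following statements are equivalent:
\begin{enumerate}
\item There is a nonconstant morphism $Y\rightarrow J$.
\item There is a nonconstant morphism $Y\rightarrow X$.
\item There is $h\in k(t)\setminus k$ for which $f(h)$ is a square in $k(Y)$.
\end{enumerate}
Moreover, the points $P_h$ with $h$ as in {\rm(3)} form a basis of $(J(k(Y))/J(k))\otimes\mathbb{Q}$,
and different $h$ give different square classes $f(h)k(t)^{\times2}$.
\end{Theorem}

For $k=\mathbb{C}$ the hypothesis holds for very general $X$.
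We actually allow a base curve of any genus $\gamma$, as long as $g\geq2\gamma+2$ (\ref{thm:main}).
As consequences we obtain the complete list of rational curves on $J/\{\pm1\}$ (\ref{cor:kummer}) and the rank of every nonconstant quadratic twist (\ref{cor:twists}).
This rank is never larger than one, in contrast with the case of elliptic curves, for which see for example \cite{RS}.

A second family that is out of reach of the bound in \cite{NP} consists of the products of elliptic curves.
Here one asks how many elliptic curves can be given positive rank by a common quadratic twist.
For two curves this was studied by Kuwata and Wang \cite{KW}; see \cite{GL} for recent work on hyperelliptic curves in such products, and \cite{GHMS} for related questions on jumps of the rank.
Over $k(t)$, three curves can always be handled (\ref{ex:three}), and Im \cite{Im} treats four curves over suitable number fields.
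We show that over $k(t)$ the answer for generic curves is exactly three:

\begin{Theorem}\label{thm:intro2}
Let $E_1,\dots,E_4$ be elliptic curves over $k$ whose $j$-invariants are algebraically independent over $\mathbb{Q}$.
Then no hyperelliptic curve admits nonconstant morphisms to all four of them.
Equivalently, there is no $d\in k(t)^\times\setminus k(t)^{\times2}$ for which all four twists $E_j^d$ have positive rank over $k(t)$.
\end{Theorem}

The proofs are differential algebra in the manner of Manin \cite{Manin}.
They start from a pairing of eigenforms which is a version of the adjoint form of Collino and Pirola \cite{CP}.
Its vanishing over a rational base is the mechanism behind Pirola's rigidity theorem for hyperelliptic curves, and wedge products of eigenforms on cyclic covers are also used by Chen, Lu and Zuo \cite{CLZ}.
We use the pairing to lift each coordinate derivation of the moduli space to the base curve.
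The new point is that these lifts {\em commute}.
This allows us to reconstruct the function $h$ in the first theorem, and to find a common first integral in the second.

Section \ref{sec:prelim} collects the background, and Section \ref{sec:lift} constructs the lifts.
Sections \ref{sec:hyp} and \ref{sec:ell}, which are independent of each other, deal with hyperelliptic Jacobians and with elliptic curves.
In Section \ref{sec:main} we deduce the two theorems and discuss their hypotheses, and Section \ref{sec:app} contains the applications.

\section{Notation and preliminaries}\label{sec:prelim}

\noindent
Throughout, $k$ is algebraically closed of characteristic zero, and {\em function field} means function field in one variable over $k$.

\subsection{Differentials and derivations}

For a function field $L$ we write $\Omega_L=\Omega_{L/k}$.
Let $W(L)\subseteq\Omega_L$ be the space of everywhere regular differentials, and $H(L)$ the space of differentials of the second kind modulo exact ones.
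We regard $W(L)$ also as a subspace of $H(L)$.
For a smooth projective curve $C$ we put $W(C)=W(k(C))$ and $H(C)=H(k(C))$.

All derivations of $L$ that we consider map $k$ to $k$.
Those that vanish on $k$ are called {\em vertical}; they form the dual of the one-dimensional $L$-vector space $\Omega_L$.
A derivation $D$ acts on $\Omega_L$ by
$$
 \Lie_D(u\,dv)=D(u)\,dv+u\,d(Dv).
$$
The operator $\Lie_D$ satisfies the Leibniz rule, is $k$-linear in $D$, and $[\Lie_D,\Lie_{D'}]=\Lie_{[D,D']}$.
For vertical $V$ we have $\Lie_V\omega=d(\omega(V))$.

\begin{Lemma}\label{lem:GM}
Let $D$ be a derivation of $L$, with restriction $\partial$ to $k$.
\begin{enumerate}
\item If $Dz=0$ for a local parameter $z$ at a place $\mathfrak{p}$, then $\Lie_D$ preserves the differentials that are regular at $\mathfrak{p}$.
\item $\Lie_D$ induces an operator $\nabla_\partial$ on $H(L)$ which depends only on $\partial$.
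\end{enumerate}
\end{Lemma}

\begin{proof}
In (1), $D$ is the restriction of the coefficientwise action of $\partial$ on $k((z))$, since the two agree on $k(z)$ and $L/k(z)$ is algebraic.
This proves (1), and shows that $\Lie_D$ preserves the vanishing of the residue at $\mathfrak{p}$.
Two extensions of $\partial$ differ by a vertical derivation, which changes $\Lie_D\omega$ by an exact differential.
Hence (2) follows.
\end{proof}

The operator $\nabla_\partial$ is the Gauss--Manin connection on the first de Rham cohomology, see \cite{Manin,KO}.
A map that commutes with it is called {\em horizontal}.

\subsection{Mordell--Weil groups}

Let $C$ be a smooth projective curve over $k$ with Jacobian $A$, and put
$$
 \Lambda(C,L)=A(L)/A(k)\cong\mathrm{Hom}(\mathrm{Jac}(L),A),
$$
a free abelian group of finite rank.
Each $P\in\Lambda(C,L)$ induces a pullback $P^*\colon H(C)\rightarrow H(L)$.
We extend the additive map $P\mapsto P^*$ linearly to $\Lambda(C,L)\otimes k$.

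\begin{Lemma}\label{lem:pullback}
The map $P\mapsto P^*$ is injective on $\Lambda(C,L)\otimes k$, and $P^*W(C)\subseteq W(L)$.
If $P\in\Lambda(C,L)\otimes\Qa$, then $P^*$ is horizontal for every derivation of $k$.
\end{Lemma}

\begin{proof}
Homomorphisms of complex abelian varieties act faithfully on rational singular cohomology.
Extending scalars and comparing with de Rham cohomology gives the injectivity over $\mathbb{C}$, hence over $k$ by the Lefschetz principle.
Pullbacks of regular differentials are regular.
The last claim holds since the Gauss--Manin connection is functorial and every derivation vanishes on $\Qa$.
\end{proof}

Now let $L/F$ be a finite abelian extension of function fields with group $G$.
We denote the eigenspace of a character $\chi\colon G\rightarrow k^\times$ by a subscript, and we abbreviate
$\Lambda_\chi(C)=(\Lambda(C,L)\otimes\Qa)_\chi$.
For $P\in\Lambda_\chi(C)$ the image of $P^*$ lies in $H(L)_\chi$.
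Since the representation $\Lambda(C,L)$ is defined over $\mathbb{Q}$,
\begin{equation}\label{eq:conj}
 \Lambda_\chi(C)\neq0\quad\Longleftrightarrow\quad\Lambda_{\chi^{-1}}(C)\neq0 .
\end{equation}
A derivation of $F$ extends uniquely to $L$, and the extension commutes with $G$.
We use the same letter for both.

\subsection{Generic curves}\label{sec:generic}

Given $c_1,\dots,c_m\in k$ algebraically independent over $\mathbb{Q}$, we choose an algebraically closed subfield $k_0$ over which they form a transcendence basis of $k$.
We let $\partial_j$ be the derivation $\partial/\partial c_j$ of $k$ over $k_0$, and we write $\nabla_j=\nabla_{\partial_j}$.
The $\partial_j$ commute, and their field of common constants is $k_0$.

\begin{Lemma}\label{lem:irred}
Let $c_1,\dots,c_m$ be as above.
\begin{enumerate}
\item If $m=2g+2$ and $X$ is the curve $y^2=\prod_j(x-c_j)$, then for every $n\geq1$ the only $k$-subspaces of $\mathrm{Sym}^nH(X)$ stable under $\nabla_1,\dots,\nabla_m$ are zero and the whole space.
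\item If $E$ is the curve $y^2=x(x-1)(x-c_j)$, then no line in $H(E)$ is stable under $\nabla_j$.
\end{enumerate}
In both cases, $P^*$ is injective for every nonzero $P$ in $\Lambda(X,L)\otimes\Qa$, respectively in $\Lambda(E,L)\otimes\Qa$.
\end{Lemma}

\begin{proof}
(1) By A'Campo \cite{AC}, the monodromy group of this family over the space of $m$ distinct ordered points of $\mathbb{C}$ has finite index in $\mathrm{Sp}_{2g}(\mathbb{Z})$.
A stable subspace is defined over a finite extension of $k'(c_1,\dots,c_m)$, for some countable algebraically closed $k'\subseteq k_0$.
After embedding $k'$ into $\mathbb{C}$, it gives a flat subbundle over a connected finite \'etale cover of a Zariski open subset of the parameter space.
Its fibre is invariant under a subgroup of finite index in $\mathrm{Sp}_{2g}(\mathbb{Z})$, hence under $\mathrm{Sp}_{2g}(\mathbb{C})$.
The symmetric powers of the standard representation of this group are irreducible.

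(2) The same argument applies, with $k_0$ replaced by the field of constants of $\partial_j$, since the monodromy group of the Legendre family has finite index in $\mathrm{SL}_2(\mathbb{Z})$.

Finally, by Lemma \ref{lem:pullback} the kernel of $P^*$ is a proper stable subspace.
\end{proof}

\section{Lifting derivations to the base curve}\label{sec:lift}

\noindent
In this section $F$ is a function field of genus $\gamma$, the extension $L/F$ is finite abelian with group $G$, and $\chi$ is a nontrivial character of $G$.
Note that $d$ is injective on $L_\chi$, since $k\cap L_\chi=0$.

\begin{Definition}
For a derivation $\partial$ of $k$, let
$$
 N_\chi(\partial)=\{\omega\in W(L)_\chi:\nabla_\partial\omega\in W(L)\}.
$$
This is a $k$-vector space.
For $\omega\in N_\chi(\partial)$ we view $\nabla_\partial\omega$ as a regular differential.
\end{Definition}

\begin{Proposition}\label{prop:lift}
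If $\dim N_{\chi^{-1}}(\partial)>2\gamma$, then $\partial$ extends to a derivation $D$ of $F$ such that
$$
 \Lie_D\omega=\nabla_\partial\omega\qquad\text{in $\Omega_L$, for all }\omega\in N_\chi(\partial).
$$
\end{Proposition}

\begin{proof}
Choose any extension $D_0$ of $\partial$ to $F$.
For $\omega\in N_\chi(\partial)$ there is a unique $q_\omega\in L_\chi$ with
$$
 \Lie_{D_0}\omega=\nabla_\partial\omega+dq_\omega ,
$$
and $q_\omega$ depends $k$-linearly on $\omega$.
Define $q_\eta$ for $\eta\in N_{\chi^{-1}}(\partial)$ in the same way, and put
$$
 b(\omega,\eta)=q_\omega\,\eta-q_\eta\,\omega .
$$

We claim that $b(\omega,\eta)\in W(F)$.
It is $G$-invariant, so it suffices to check that it is regular at each place $\mathfrak{p}$ of $L$.
Choose a vertical derivation $V$ of $L$ such that $D_0+V$ vanishes on a local parameter at $\mathfrak{p}$.
By Lemma \ref{lem:GM}(1), the differential
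$$
 d(q_\omega+\omega(V))=\Lie_{D_0+V}\,\omega-\nabla_\partial\omega
$$
is regular at $\mathfrak{p}$.
Hence $q_\omega+\omega(V)$ has no pole at $\mathfrak{p}$, and the same holds for $q_\eta+\eta(V)$.
Since $\omega(V)\eta=\eta(V)\omega$, we have
$$
 b(\omega,\eta)=(q_\omega+\omega(V))\,\eta-(q_\eta+\eta(V))\,\omega,
$$
and the claim follows.

For $\omega\neq0$ let $V_\omega$ be the vertical derivation of $L$ with $\omega(V_\omega)=q_\omega$, and define $V_\eta$ likewise.
It commutes with $G$, because $\omega$ and $q_\omega$ belong to the same character, so it restricts to $F$.
For nonzero $\omega$ and $\eta$ we have $b(\omega,\eta)=\eta(V_\omega-V_\eta)\,\omega$, which vanishes only if $V_\omega=V_\eta$.

Let $\omega_1,\omega_2\in N_\chi(\partial)$ be nonzero.
The linear map $\eta\mapsto(b(\omega_1,\eta),b(\omega_2,\eta))$ takes values in a space of dimension $2\gamma$, so its kernel contains some $\eta\neq0$.
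Thus $V_{\omega_1}=V_\eta=V_{\omega_2}$.
Subtracting this common value from $D_0$ gives $D$.
\end{proof}

\begin{Lemma}\label{lem:commute}
Let $D,D'$ be derivations of $F$ whose restrictions to $k$ commute.
If $\Lie_D\Lie_{D'}\omega=\Lie_{D'}\Lie_D\omega$ for one nonzero $\omega\in(\Omega_L)_\chi$, then $[D,D']=0$.
\end{Lemma}

\begin{proof}
The derivation $V=[D,D']$ is vertical, and $d(\omega(V))=\Lie_V\omega=0$.
As $\omega(V)\in L_\chi$, we get $\omega(V)=0$, hence $V=0$.
\end{proof}

\section{Characterizing points on hyperelliptic Jacobians}\label{sec:hyp}

\noindent
We keep the notation of Section \ref{sec:lift}.
Let $X$ be the curve $y^2=f(x)=\prod_{j=1}^m(x-c_j)$, where $m=2g+2$, the $c_j$ are algebraically independent over $\mathbb{Q}$, and
$$
 g\geq\max\{3,\,2\gamma+2\}.
$$
For $R\in k(x)$ we write $\form{R}=R\,dx/y$, so that
$$
 W:=W(X)=\{\form{R}:R\in k[x],\ \deg R\leq g-1\}.
$$
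For $h\in F\setminus k$ we fix a square root of $f(h)$ and define $P_h$ as in the introduction.
Then $P_h^*\form{R}=R(h)\,dh/\sqrt{f(h)}$.
This section proves the following result.

\begin{Proposition}\label{prop:hyp}
If $0\neq P\in\Lambda_\chi(X)$, then there are $h\in F\setminus k$ and $\alpha\in k^\times$ such that $\sqrt{f(h)}\in L_\chi$ and $P=\alpha P_h$ in $\Lambda(X,L)\otimes k$.
\end{Proposition}

Fix such a $P$ and put $\varphi=P^*$.
By \eqref{eq:conj} there is also a nonzero $P'\in\Lambda_{\chi^{-1}}(X)$; put $\varphi'=P'^*$.
Both maps are horizontal and injective, and they send $W$ into $W(L)_\chi$ and $W(L)_{\chi^{-1}}$, respectively.

\subsection{Commuting lifts}

We extend $\partial_j$ to $k(X)$ by $\partial_jx=0$ and write $\Lie_j=\Lie_{\partial_j}$.
The $\Lie_j$ commute, and
$$
 \Lie_j\form{R}=\Big\langle\partial_jR+\frac{R}{2(x-c_j)}\Big\rangle .
$$
In particular, for $n\in\mathbb{Z}$,
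\begin{equation}\label{eq:lower}
 \Lie_j\form{(x-c_j)^nR}=\big(\tfrac12-n\big)\form{(x-c_j)^{n-1}R}\qquad\text{if }\partial_jR=0 .
\end{equation}
The subspace $W_j=\{\form{R}\in W:R(c_j)=0\}$ has dimension $g-1>2\gamma$, and $\Lie_jW_j\subseteq W$.
Hence $\varphi(W_j)\subseteq N_\chi(\partial_j)$ and $\varphi'(W_j)\subseteq N_{\chi^{-1}}(\partial_j)$.
By Proposition \ref{prop:lift}, $\partial_j$ extends to a derivation $D_j$ of $F$ with
\begin{equation}\label{eq:Dj}
 \Lie_{D_j}\varphi(\omega)=\varphi(\Lie_j\omega)\qquad\text{for }\omega\in W_j .
\end{equation}

\begin{Lemma}\label{lem:Dcommute}
The derivations $D_1,\dots,D_m$ commute.
\end{Lemma}

\begin{proof}
Let $i\neq j$.
Since $g\geq3$, the form $\omega=\form{(x-c_i)(x-c_j)}$ lies in $W_i\cap W_j$.
By \eqref{eq:lower}, $\Lie_j\omega=-\frac12\form{x-c_i}\in W_i$.
Applying \eqref{eq:Dj} twice, we find $\Lie_{D_i}\Lie_{D_j}\varphi(\omega)=\frac14\varphi\form{1}$.
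This is symmetric in $i$ and $j$, so Lemma \ref{lem:commute} applies.
\end{proof}

Let $\mathcal{M}$ be the space of differentials on $X$ that are anti-invariant under the hyperelliptic involution and regular outside the Weierstrass points.
Explicitly,
$$
 \mathcal{M}=\{\form{R}:R\in k[x,1/f],\ \deg R\leq g-1\},
$$
where $\deg$ is the order of the pole at infinity.
This space is stable under the $\Lie_j$, and its elements are of the second kind.

\begin{Lemma}\label{lem:extend}
The restriction $\varphi|_W$ extends to a $k$-linear map $\Phi\colon\mathcal{M}\rightarrow(\Omega_L)_\chi$ with
$\Phi\circ\Lie_i=\Lie_{D_i}\circ\Phi$ for all $i$.
\end{Lemma}

\begin{proof}
By \eqref{eq:lower}, $\Lie_j^n\form{1}$ is a nonzero multiple of $\form{(x-c_j)^{-n}}$.
Partial fractions show that the forms $\Lie_j^n\form{1}$, for $1\leq j\leq m$ and $n\geq1$, are a basis of a complement of $W$ in $\mathcal{M}$.
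Define
$$
 \Phi(\Lie_j^n\form{1})=\Lie_{D_j}^n\varphi\form{1},
$$
and put $\mathcal{M}_j=W+\sum_nk\,\Lie_j^n\form{1}$, which is stable under $\Lie_j$.

The map $\Phi\Lie_i-\Lie_{D_i}\Phi$ is $k$-linear.
It vanishes on $W_i$ by \eqref{eq:Dj}, and on $\Lie_i^n\form{1}$ for $n\geq0$ by definition.
Hence it vanishes on $\mathcal{M}_i$, for every $i$.

Now let $j\neq i$ and $\omega=\form{x-c_i}$.
Both $\omega$ and $\Lie_i\omega$ lie in $W\subseteq\mathcal{M}_j$.
Using the previous paragraph and Lemma \ref{lem:Dcommute}, we get
$$
 \Phi\Lie_i\Lie_j^n\omega=\Phi\Lie_j^n\Lie_i\omega=\Lie_{D_j}^n\Lie_{D_i}\Phi\omega
 =\Lie_{D_i}\Lie_{D_j}^n\Phi\omega=\Lie_{D_i}\Phi\Lie_j^n\omega .
$$
As $\Lie_j^n\omega$ is a nonzero multiple of $\form{(x-c_i)(x-c_j)^{-n}}$, these forms span $\mathcal{M}_j$ modulo $W$.
So $\Phi\Lie_i-\Lie_{D_i}\Phi$ vanishes on every $\mathcal{M}_j$, and therefore on $\mathcal{M}$.
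\end{proof}

\subsection{Projective symmetries}

Moving all the $c_j$ by a fractional linear transformation does not change $X$.
Accordingly, for $l\in\{0,1,2\}$ we consider the derivation
$$
 \delta_l=x^l\frac{d}{dx}+\sum_jc_j^l\partial_j
$$
of $k(X)$, where $d/dx$ is vertical.
We have
$$
 \frac{\delta_ly}{y}=\frac12\sum_j\frac{x^l-c_j^l}{x-c_j},
$$
which equals $0$, $\ g+1$ and $(g+1)x+\frac12\sum_jc_j$ in the three cases, and
$$
 \Lie_{\delta_l}\form{x^n}=\Big\langle(n+l)x^{n+l-1}-x^n\,\frac{\delta_ly}{y}\Big\rangle .
$$
For $l=2$ and $n=g-1$ the terms of degree $g$ cancel, so $\Lie_{\delta_l}W\subseteq W$ in all cases.
Proposition \ref{prop:lift} thus gives a derivation $T_l$ of $F$ extending $\sum_jc_j^l\partial_j$ with
\begin{equation}\label{eq:Tl}
 \Lie_{T_l}\varphi(\omega)=\varphi(\Lie_{\delta_l}\omega)\qquad\text{for }\omega\in W .
\end{equation}
The derivation
$$
 V_l=T_l-\sum_jc_j^lD_j
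$$
of $F$ is vertical.
By \eqref{eq:Tl} and Lemma \ref{lem:extend} we have $\Lie_{V_l}\varphi(\omega)=\Phi(\Lie_{x^ld/dx}\,\omega)$ for $\omega\in W$, that is,
\begin{equation}\label{eq:Vl}
 d\big(\varphi\form{R}(V_l)\big)=\Phi\big(d(x^lR/y)\big)\qquad\text{for }R\in k[x],\ \deg R\leq g-1 .
\end{equation}
The right hand side depends only on $x^lR$, and $d$ is injective on $L_\chi$.
Therefore
\begin{equation}\label{eq:shift}
 \varphi\form{xR}(V_0)=\varphi\form{R}(V_1)\quad\text{for }\deg R\leq g-2,
 \qquad\quad\varphi\form{x^2}(V_0)=\varphi\form{1}(V_2).
\end{equation}

\begin{Lemma}\label{lem:V0}
We have $V_0\neq0$.
\end{Lemma}

\begin{proof}
Suppose that $V_0=0$.
Then $V_1=V_2=0$ by \eqref{eq:shift}, so \eqref{eq:Vl} shows that $\Phi$ vanishes on $d(R/y)$ for all polynomials $R$ of degree at most $g+1$.
The kernel of $\Phi$ is stable under $\Lie_j$.
Hence it also contains $\Lie_j^nd(1/y)$, which is a nonzero multiple of $d((x-c_j)^{-n}/y)$.
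An exact form in $\mathcal{M}$ has an anti-invariant primitive without poles outside the Weierstrass points, so it equals $d(R/y)$ with $R\in k[x,1/f]$ and $\deg R\leq g+1$.
By partial fractions, $\Phi$ vanishes on all exact forms in $\mathcal{M}$.

The image of $\mathcal{M}$ in $H(X)$ is nonzero and stable, so it is all of $H(X)$ by Lemma \ref{lem:irred}.
Thus $\Phi$ induces a nonzero $k$-linear map $\Psi\colon H(X)\rightarrow\Omega_L$ with $\Psi\nabla_j=\Lie_{D_j}\Psi$.
Taking products, we obtain for each $n\geq1$ a nonzero map from $\mathrm{Sym}^nH(X)$ to the $n$-th tensor power of $\Omega_L$ over $L$.
Its kernel is stable under the $\nabla_j$, so it is injective, again by Lemma \ref{lem:irred}.
Hence for linearly independent $\eta_0,\eta_1,\eta_2\in H(X)$, the elements $\Psi(\eta_1)/\Psi(\eta_0)$ and $\Psi(\eta_2)/\Psi(\eta_0)$ of $L$ are algebraically independent over $k$.
This is impossible in a function field in one variable.
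\end{proof}

\subsection{Recovering the function}

\begin{proof}[Proof of Proposition \ref{prop:hyp}]
By Lemma \ref{lem:V0} we can write $V_1=hV_0$ with $h\in F$.
Put $\theta=\varphi\form{1}$.
Then \eqref{eq:shift} gives
$$
 \varphi\form{R}=R(h)\,\theta\qquad\text{for all }\form{R}\in W,
$$
and $h\notin k$ because $\varphi$ is injective.
Write $\theta=a\,dh$ with $0\neq a\in L_\chi$, and let $\beta=a^2f(h)$.
We show that $\beta$ is a constant.

Applying \eqref{eq:Dj} and \eqref{eq:lower} to $\form{x-c_j}$ and to $\form{x(x-c_j)}$, we get
$$
 \Lie_{D_j}\big((h-c_j)\theta\big)=-\tfrac12\theta,\qquad
 \Lie_{D_j}\big(h(h-c_j)\theta\big)=-\tfrac12h\theta .
$$
Comparing the two equations gives $D_jh=0$.
The first one then says that $D_ja=a/(2(h-c_j))$.
Since $D_jf(h)=-f(h)/(h-c_j)$, it follows that $D_j\beta=0$.

Similarly, \eqref{eq:Tl} applied to $\form{1}$ and $\form{x}$ gives $\Lie_{T_0}\theta=0$ and $\Lie_{T_0}(h\theta)=\theta$.
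Hence $T_0h=1$, and then $T_0a=0$.
As $T_0(h-c_j)=0$ for all $j$, we obtain $T_0\beta=0$.

Consequently $V_0\beta=0$.
Since $V_0$ is vertical and nonzero, $\beta\in k$, and so $\beta\in k_0$ because $D_j\beta=0$ for all $j$.
Thus $a=\alpha/\sqrt{f(h)}$ for some $\alpha\in k_0^\times$.
In particular $\sqrt{f(h)}\in L_\chi$, and $\varphi$ agrees with $\alpha P_h^*$ on $W$.
The map $\varphi-\alpha P_h^*$ commutes with the $\nabla_j$ and has nonzero kernel, so it is zero by Lemma \ref{lem:irred}.
By Lemma \ref{lem:pullback}, $P=\alpha P_h$.
\end{proof}

\section{Bounding simultaneous twists of elliptic curves}\label{sec:ell}

\noindent
Now let $F=k(t)$, let $c_1,\dots,c_4\in k$ be algebraically independent over $\mathbb{Q}$, and let $E_j$ be the curve $y^2=x(x-1)(x-c_j)$.
We write $k_j$ for the algebraic closure of $k_0(c_j)$ in $k$.
This is the field of common constants of the $\partial_i$ with $i\neq j$, and $k_i\cap k_j=k_0$ for $i\neq j$.

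\begin{Proposition}\label{prop:ell}
Let $L/k(t)$ be a finite abelian extension and $\chi$ a nontrivial character of its Galois group.
Then $\Lambda_\chi(E_j)=0$ for at least one $j\in\{1,2,3,4\}$.
\end{Proposition}

Assume to the contrary that there are nonzero $P_j\in\Lambda_\chi(E_j)$ for all $j$.
Replacing $L$ by the fixed field of $\ker\chi$, we may assume that $L/F$ is cyclic of degree $N$ and that $\chi$ is faithful.
The forms $\theta_j=P_j^*(dx/y)\in W(L)_\chi$ are nonzero by Lemma \ref{lem:irred}.

For $i\neq j$ the equation of $E_j$ does not involve $c_i$, so $\nabla_i\theta_j=0$.
In the same way, \eqref{eq:conj} gives a nonzero element of $N_{\chi^{-1}}(\partial_i)$.
By Proposition \ref{prop:lift}, with $\gamma=0$, each $\partial_i$ extends to a derivation $D_i$ of $F$ with
\begin{equation}\label{eq:theta}
 \Lie_{D_i}\theta_j=0\qquad\text{for }i\neq j .
\end{equation}
Any two of the $D_i$ annihilate a common $\theta_j$, so they commute by Lemma \ref{lem:commute}.

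\subsection{A common first integral}

\begin{Lemma}\label{lem:integral}
There is $u\in F\setminus k$ with $D_iu=0$ for all $i$.
\end{Lemma}

\begin{proof}
Write $\Lie_{D_j}\theta_j=B_j\theta_j$ with $B_j\in F$.
If $B_j$ were in $k$, then $dx/y$ would span a line in $H(E_j)$ stable under $\nabla_j$, contrary to Lemma \ref{lem:irred}.
So $B_j\notin k$.
For $i\neq j$, commutativity and \eqref{eq:theta} give $D_iB_j=0$.

Let $C$ be the field of common constants of $D_2,D_3,D_4$ in $F$.
It contains $k_1(B_1)$ and is stable under $D_1$; let $C_0$ be the field of constants of $D_1$ in $C$.
The elements $c_2,c_3,c_4$ are algebraically independent over $C$, as $D_ic_j=\delta_{ij}$, and $F$ is algebraic over $C'=C(c_2,c_3,c_4)$.
The derivation $D_1$ acts coefficientwise on the rational function field $C'$, so its field of constants there is $C_0(c_2,c_3,c_4)$.
Since $D_1B_2=0$, the coefficients of the minimal polynomial of $B_2$ over $C'$ are constants of $D_1$.
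Thus $B_2$ is algebraic over $C_0(c_2,c_3,c_4)$.
As $B_2\notin k$, we conclude that $C_0\not\subseteq k$.
\end{proof}

Among all such $u$ we choose one for which $[F:k(u)]$ is minimal.
Write $\theta_j=A_j\,du$ with $A_j\in L_\chi$, and put
$$
 L_j=k(u,A_j)\subseteq L,\qquad Z_j=k(u,A_j^N)\subseteq F,\qquad d_j=[Z_j:k(u)].
$$
Branch points will always be taken with respect to $k(u)$, and are viewed as elements of $\PP^1(k)$.

\begin{Lemma}\label{lem:branch}
For each $j$ the following holds.
\begin{enumerate}
\item All branch points of $L_j$ lie in $\PP^1(k_j)$.
\item $L_j$ has a branch point outside $\PP^1(k_0)$.
\item If $d_j>1$, then $Z_j$ has a branch point outside $\PP^1(k_0)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By \eqref{eq:theta}, $D_iA_j=0$ for $i\neq j$.
So the minimal polynomial of $A_j$ over $k(u)$ has its coefficients in $k_j(u)$.

For (2) and (3), recall that in characteristic zero the \'etale fundamental group of a punctured line does not change under an extension of algebraically closed fields \cite[Exp.~XIII]{SGA1}.
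Thus a finite extension of $k(u)$ with all branch points in $\PP^1(k_0)$ is the compositum of $k$ with a finite extension of $k_0(u)$.
Inside $L$, the elements of the latter are annihilated by all $D_i$.

(2) If $L_j$ were of this form, then $H(L_j)$ would have a basis annihilated by $\nabla_j$.
The same would hold for each subspace stable under $\nabla_j$, as one sees from its reduced echelon basis.
The image of $P_j^*$ is such a subspace, since it is spanned by $\theta_j$ and $\nabla_j\theta_j$.
This contradicts Lemma \ref{lem:irred}(2).

(3) The field $Z_j$ has genus zero by L\"uroth's theorem.
If it were of this form, then $Z_j=k(u')$ with $u'$ annihilated by all $D_i$, and the choice of $u$ would force $d_j=1$.
\end{proof}

\subsection{Counting ramification}

For a finite extension $Z/k(u)$ and $b\in\PP^1(k)$ let
$$
 r_b(Z)=1-\frac{\#\{\text{places of $Z$ above $b$}\}}{[Z:k(u)]} .
$$
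Then $r_b(Z)\leq r_b(Z')$ for $Z\subseteq Z'$, with equality if $Z'/Z$ is unramified above $b$.
If $Z$ has genus zero, the Riemann--Hurwitz formula reads
\begin{equation}\label{eq:RH}
 \sum_br_b(Z)=2-\frac{2}{[Z:k(u)]}<2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:ell}]
We first find for each $j$ a point $b_j\in k_j\setminus k_0$ with
$$
 r_{b_j}(F)\geq\begin{cases}1/d_j&\text{if }d_j>1,\\ 1/2&\text{if }d_j=1.\end{cases}
$$
If $d_j>1$, take a branch point of $Z_j$ as in Lemma \ref{lem:branch}(3).
Then $r_{b_j}(F)\geq r_{b_j}(Z_j)\geq1/d_j$.

If $d_j=1$, take a branch point of $L_j$ as in Lemma \ref{lem:branch}(2).
Now $L_j/k(u)$ is a Kummer extension, hence Galois, so $r_{b_j}(L_j)\geq1/2$.
Pick $i\neq j$.
Then $L_i/k(u)$ is unramified at $b_j$ by Lemma \ref{lem:branch}(1), and $L=FL_i$ because $\chi$ is faithful.
So $L/F$ is unramified above $b_j$, and $r_{b_j}(F)=r_{b_j}(L)\geq r_{b_j}(L_j)\geq1/2$.

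The four points $b_j$ are distinct.
If all $d_j$ are $1$, they contribute at least $2$ to the sum \eqref{eq:RH} for $F$, which is impossible.
Otherwise we may assume that $d_1\geq2$ is the largest of the $d_j$.
The branch points of $Z_1$ lie in $\PP^1(k_1)$, which contains none of $b_2,b_3,b_4$.
Hence
$$
 \sum_br_b(F)\;\geq\;\sum_br_b(Z_1)+\sum_{j=2}^4r_{b_j}(F)\;\geq\;2-\frac{2}{d_1}+\frac{3}{d_1}\;>\;2,
$$
and this again contradicts \eqref{eq:RH}.
\end{proof}

\section{Main Theorem}\label{sec:main}

\noindent
We can now state the result on hyperelliptic Jacobians in full.
We write $F^{\mathrm{ab}}$ for the maximal abelian extension of $F$.

\begin{Theorem}\label{thm:main}
Let $F$ be a function field of genus $\gamma$ over $k$, and let $g\geq\max\{3,2\gamma+2\}$.
Let $f\in k[x]$ be monic of degree $2g+2$, with roots algebraically independent over $\mathbb{Q}$, and let $J$ be the Jacobian of the curve $X$ given by $y^2=f(x)$.
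\begin{enumerate}
\item[(i)] The square classes $f(h)F^{\times2}$, for $h\in F\setminus k$, are nontrivial and pairwise distinct.
\item[(ii)] The points $P_h$, for $h\in F\setminus k$, form a basis of $(J(F^{\mathrm{ab}})/J(k))\otimes\mathbb{Q}$.
\item[(iii)] If $\gamma=0$, then $J(F(\sqrt{f(h)}))=J(k)\oplus\mathbb{Z}P_h$ for every $h\in F\setminus k$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(i) If $f(h)$ were a square in $F$, then $k(X)$ would embed into $F$, but $\gamma<g$.
Suppose that $h\neq h'$ give the same class, and let $\chi$ be the nontrivial character of the corresponding quadratic extension.
Then $P_h+P_{h'}\in\Lambda_\chi(X)$.
By Proposition \ref{prop:hyp} there are $h''\in F$ and a differential $\theta''$ with
$$
 R(h)\frac{dh}{\sqrt{f(h)}}+R(h')\frac{dh'}{\sqrt{f(h')}}=R(h'')\,\theta''\qquad\text{for }R=1,x,x^2,
$$
where we take $\theta''=0$ if $P_h+P_{h'}=0$.
By linearity this holds for all $R\in F[x]$ of degree at most two.
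The choice $R=(x-h')(x-h'')$ gives $h''=h$, and the choice $R=(x-h)(x-h'')$ gives $h''=h'$, a contradiction.

(ii) Let $L/F$ be finite abelian.
For the trivial character we have $\Lambda_1(X)=0$, since a nonzero element would give an injection $H(X)\rightarrow H(F)$ by Lemma \ref{lem:irred}.
For $\chi\neq1$, Proposition \ref{prop:hyp} and (i) show that $\Lambda_\chi(X)$ is zero unless $\sqrt{f(h)}\in L_\chi$ for some $h\in F\setminus k$.
In that case $h$ is unique, and $\Lambda_\chi(X)$ is the line spanned by $P_h$.
So the $P_h$ with $\sqrt{f(h)}\in L$ form a basis of $\Lambda(X,L)\otimes\Qa$, hence of $\Lambda(X,L)\otimes\mathbb{Q}$.
Now pass to the union over all $L$.

(iii) Let $L=F(\sqrt{f(h)})$.
By the above, $\Lambda(X,L)$ is infinite cyclic, and we have to show that $P_h$ is not divisible in it by any $n\geq2$.
If it were, then $P_h\in nJ(L)$, as $J(k)$ is divisible.
Hence $L$ would contain the function field of the connected \'etale cover $X_n\rightarrow X$ with group $(\mathbb{Z}/n)^{2g}$ that is induced by multiplication by $n$ on $J$.
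The quotients of regular differentials of $L$ lie in the rational field $F$, so the canonical image of $X_n$ is rational and $X_n$ is hyperelliptic.
The group $(\mathbb{Z}/n)^{2g}$ acts freely on $X_n$, so it does not contain the hyperelliptic involution, and it embeds into $\mathrm{PGL}_2(k)$.
But every finite abelian subgroup of $\mathrm{PGL}_2(k)$ is generated by two elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro1}]
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are clear.
The rest is Theorem \ref{thm:main}(i) and the proof of (ii), for $F=k(t)$ and $L=k(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro2}]
The curves have Legendre equations with algebraically independent parameters.
Let $L=k(t)(\sqrt d)$ be a quadratic extension, with nontrivial character $\chi$.
Since $E_j(k(t))=E_j(k)$, the following are equivalent: $E_j$ has a nonconstant point over $L$; the twist $E_j^d$ has positive rank; and $\Lambda_\chi(E_j)\neq0$.
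Now apply Proposition \ref{prop:ell}.
\end{proof}

\subsection{Sharpness of the bounds}

\begin{Example}
Theorem \ref{thm:intro1} fails for $g=2$.
For generic $X$ of genus two we have $\mathrm{End}(J)=\mathbb{Z}$, and a Richelot isogeny $\mathrm{Jac}(X')\rightarrow J$ of degree $4$ gives a nonconstant map from a curve $X'$ of genus two to $J$.
A nonconstant map $X'\rightarrow X$ would be an isomorphism, and $J$ would then have an endomorphism of degree $4$, which it does not.
\end{Example}

\begin{Example}\label{ex:three}
The following well-known construction shows that Theorem \ref{thm:intro2} fails for three curves.
Let $E_j$ be given by $y^2=x(x-1)(x-c_j)$, with distinct $c_1,\dots,c_n$, and let $F_n$ be generated over $k(u)$ by the square roots of $(u-c_j)/(u-c_1)$ for $2\leq j\leq n$.
Over $F_n$, the twist of each $E_j$ by $d=u(u-1)(u-c_1)$ has a nontorsion point with $x=u$.
By Riemann--Hurwitz, $F_3$ has genus zero and $F_4$ has genus one.
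So three curves are always dominated by a common hyperelliptic curve, and in Theorem \ref{thm:intro2} the field $k(t)$ cannot be replaced by an arbitrary function field of genus one.
\end{Example}

\section{Applications}\label{sec:app}

\subsection{Kummer varieties}

A nonconstant morphism $\PP^1\rightarrow A/\{\pm1\}$ does not lift to $A$.
It therefore lifts to a point $P\in A(L)$ with $\sigma P=-P$, where $L/k(t)$ is quadratic and $\sigma$ generates its Galois group.

\begin{Corollary}\label{cor:kummer}
Let $X$ be as in Theorem \ref{thm:intro1}, embedded into $J$ by means of a Weierstrass point.
\begin{enumerate}
\item Every nonconstant morphism from a hyperelliptic curve $Y$ to $J$ is the composite of a morphism $Y\rightarrow X$, multiplication by a nonzero integer, and a translation.
\item The rational curves on $J/\{\pm1\}$ are exactly the images of the curves $[n]X+\varepsilon$ with $n\geq1$ and $\varepsilon\in J[2]$.
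\end{enumerate}
\end{Corollary}

\begin{proof}
By Theorem \ref{thm:main}, a nonconstant point of $J$ over a quadratic extension of $k(t)$ has the form $P=nP_h+\varepsilon$ with $n\neq0$ and $\varepsilon\in J(k)$.
This is (1).
Since $\sigma P_h=-P_h$, the condition $\sigma P=-P$ means that $2\varepsilon=0$.
Conversely, for $\varepsilon\in J[2]$ the image of $[n]X+\varepsilon$ is dominated by the quotient of $X$ by its hyperelliptic involution, and so is rational.
\end{proof}

\begin{Corollary}
Let $A=E_1\times\dots\times E_n$, where $n\geq4$ and the $j$-invariants are algebraically independent over $\mathbb{Q}$.
Then the rational curves on $A/\{\pm1\}$ lie in finitely many subvarieties of dimension three.
In particular, they are not Zariski dense.
\end{Corollary}

\begin{proof}
Let $P=(P_1,\dots,P_n)$ be the point attached to a rational curve.
By Theorem \ref{thm:intro2}, at most three of the $P_j$ are nonconstant.
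The others satisfy $P_j=\sigma P_j=-P_j$, so they lie in the finite groups $E_j[2]$.
\end{proof}

\subsection{Ranks of quadratic twists}

The uniqueness in Theorem \ref{thm:main}(i) lets us descend to any field of definition, for instance to the finitely generated field $\mathbb{Q}(c_1,\dots,c_{2g+2})$.

\begin{Corollary}\label{cor:twists}
Let $K$ be a field of characteristic zero, and let $f\in K[x]$ be monic of degree $2g+2\geq8$, with roots algebraically independent over $\mathbb{Q}$.
Let $J$ be the Jacobian of $y^2=f(x)$, and let $d\in K(t)^\times$ be outside $K^\times K(t)^{\times2}$.
Then
$$
 \operatorname{rank}J^d(K(t))=\begin{cases}1&\text{if }d\in f(h)K(t)^{\times2}\text{ for some }h\in K(t)\setminus K,\\ 0&\text{otherwise.}\end{cases}
$$
\end{Corollary}

\begin{proof}
Let $k$ be an algebraic closure of $K$, and note that $d$ is not a square in $k(t)$.
By Theorem \ref{thm:main}, $J^d(k(t))$ has rank zero unless $d\in f(h)k(t)^{\times2}$ for some $h\in k(t)\setminus k$, and in that case it has rank one.
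Such an $h$ is unique, hence fixed by $\mathrm{Gal}(k/K)$.
So $h\in K(t)$ and $d\in e\,f(h)K(t)^{\times2}$ for some $e\in K^\times$.
The line $J^d(k(t))\otimes\mathbb{Q}$ is spanned by the class of $(h,\sqrt{f(h)})-(h,-\sqrt{f(h)})$, on which $\mathrm{Gal}(k/K)$ acts through the character of $\sqrt e$.
Thus $J^d(K(t))$ has rank one if $e$ is a square in $K$, and rank zero if it is not.
\end{proof}

Our arguments differentiate with respect to the moduli, and so they say nothing about curves defined over $\Qa$.
Nor do they bound the ranks of the twists of a single elliptic curve, for which the spaces $W_j$ are zero.
We therefore close with a question.

\begin{Question}
Is there a hyperelliptic curve over $\Qa$ for which Corollary \ref{cor:kummer} holds?
Are there four elliptic curves over $\Qa$ that are not dominated by a common hyperelliptic curve?
\end{Question}

\end{document}
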